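# The exact price of streaming PCA: a sharp trade-off between samples, memory and passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the spiked covariance model $N(0,I+\theta vv^\top)$ on $\mathbb R^d$, we show that the threshold for recovering $v$ with $p$ passes and $M$ bits of memory is
$$n^*=\frac d{\theta^2}\cdot\frac{\log(d^2/M)}{p\,\bigl(1-(M/d^2)^{1/p}\bigr)}$$
samples. The lower bound holds for all algorithms, and an efficient algorithm matches its leading constant. In particular, the $d\log d$ burn-in of Oja's algorithm is unavoidable in near-linear memory, constant included. We also find the exact optimal one-pass risk: it is the risk of offline PCA with $n^*$ samples discarded. An estimator attaining this risk gives entrywise confidence intervals.

## 1. Results

A central question in streaming PCA is how much of the accuracy of offline PCA survives a memory constraint. It has been studied for estimation [1–4] and for inference, including the entrywise theory of Kumar, Pandey and Sarkar [5] and later work [6]. From a random start, the known guarantees need at least a logarithmic factor more samples than offline PCA. We show that this loss is inherent, and we compute it.

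**Model.** Fix a known $\theta>0$. Draw $v$ from the uniform measure $\sigma$ on $S^{d-1}$, and then draw $x_1,\dots,x_n$ independently from $N(0,I+\theta vv^\top)$.

A *$(p,M)$-algorithm* reads this sequence $p$ times, in order, and keeps $M$ bits between samples. Its update is any measurable function of the state, the current sample, the time, and a free random seed. Its output is a unit vector $\hat v$ determined by the final state and the seed.

Logarithms are natural. Put
$$\Psi(y)=\frac y{1-e^{-y}},\qquad n^*=\frac d{\theta^2}\,\Psi\Bigl(\frac1p\log\frac{d^2}M\Bigr).$$

**Theorem 1 (sharp threshold).** For $\epsilon\in(0,1)$ there are $c,C>0$, depending only on $\theta$ and $\epsilon$, such that the following hold.

**(a)** If $d\le M<d^2$ and $n\le(1-\epsilon)n^*$, every $(p,M)$-algorithm satisfies
$$\mathbb E\langle\hat v,v\rangle^2\le C\,p\,(M/d^2)^{\epsilon/5}.$$

**(b)** If $d\log^6d\le M\le d^{2-\epsilon}$, $n\ge(1+\epsilon)n^*$ and $d\ge C$, there is a polynomial-time $(p,M)$-algorithm that, for every $v$, achieves $|\langle\hat v,v\rangle|\ge c$ with probability at least $1-d^{-2}$.

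The bound in (a) tends to zero whenever $M=o(d^2)$ and $p=(d^2/M)^{o(1)}$. This covers the whole trade-off. Already for $p\gg\log(d^2/M)$ we have $n^*\sim d/\theta^2$, the threshold of offline PCA [7].

**Theorem 2 (exact one-pass risk).** Let $p=1$ and $d\log^6d\le M\le d^{2-\alpha}$ for a fixed $\alpha>0$, so that $n^*\sim\theta^{-2}d\log(d^2/M)$. Let $d\to\infty$ with $n/n^*\to\kappa<\infty$. Let $R$ be the infimum of $\mathbb E\sin^2(\hat v,v)$ over all $(1,M)$-algorithms.

If $\kappa<1$, then $R\to1$. If $\kappa>1$, then
$$R=(1+o(1))\,\frac{1+\theta}{\theta^2}\cdot\frac d{n-n^*}.$$
In the second case a polynomial-time algorithm attains this risk and, for each fixed coordinate $i$, satisfies
$$\sqrt{n-n^*}\,\bigl(\hat v_i-\operatorname{sign}\langle\hat v,v\rangle\,v_i\bigr)\ \Rightarrow\ N\Bigl(0,\frac{1+\theta}{\theta^2}\Bigr).$$

For example, one pass with $d^{1.99}$ bits still needs $\Omega(d\log d)$ samples. Succeeding with $O(d)$ samples needs $\Omega(\log(d^2/M))$ passes, and hence $\Omega(d^2)$ bits if the number of passes is bounded.

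The lower bounds apply to any class of distributions that contains this model. The matching upper bounds are proved for this model only.

### Best previous results

- **Particular algorithms.** Mitliagkas, Caramanis and Jain [1] gave a linear-memory algorithm using $\tilde O(d)$ samples. Ben Arous, Gheissari and Jagannath [8] identified the $d\log d$ scale for online SGD. Dey [9] proved that Oja's algorithm, at its best constant step size, has threshold exactly $\theta^{-2}d\log d$ in our notation. Theorem 1 shows that no one-pass algorithm with $d^{1+o(1)}$ bits beats this threshold. It also explains Dey's observation that the constant equals the offline one.
- **Restricted access.** Simchowitz, El Alaoui and Recht [10] proved logarithmic lower bounds for algorithms limited to matrix–vector queries.
- **General memory bounds.** Dudeja and Hsu [11] and Garg, Hastings, Pabbaraju and Sharan [12] bound the product $npM$ for tensor PCA and sparse PCA. In our model such a bound cannot exceed $\tilde O(d^2)$, so it says nothing when $M=d^{1.01}$.
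- **Other settings.** Quadratic memory bounds are known for PCA on adversarial streams [13] and for high-precision regression [14, 15].

To my knowledge, no $\omega(d)$ sample lower bound was known in this model for general algorithms with $d\,\mathrm{polylog}\,d$ bits, even for one pass.

The main new tool is Proposition 3, a sharp bound on how much one block of data can add to a transcript. Its use of a net together with a transport inequality is inspired by work on low-complexity Gibbs measures [16]. We also use the rectangle property of protocols, as in [17], and a Fisher information bound in the style of [18].

## 2. Standard tools

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm.

A *block* is an $m\times d$ matrix of samples. It can be written $X=Z+\sqrt\theta\,gv^\top$ with $Z$ and $g$ independent standard Gaussians. Its law given $v$ is $\mathbb P_v$, and $\mathbb P_0$ is the law of $Z$. We write $\mu f=\int f\,d\mu$. Other notation is local to each section.

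Besides standard Gaussian and chi-square tail bounds, we use the following facts.

**(T1)** The Donsker–Varadhan inequality states that $\mu f\le \mathrm{KL}(\mu\|\nu)+\log\nu e^f$. Also, $I(U;V)\le\mathbb E\,\mathrm{KL}(\mathrm{Law}(V|U)\|\nu)$ for every measure $\nu$ of mass at most one.

**(T2)** Any law $\mu$ can be coupled with the standard Gaussian law $\nu$ at mean squared distance at most $2\,\mathrm{KL}(\mu\|\nu)$ (Talagrand [19]).

**(T3)** Let $\nu\propto e^{-V}\sigma$, where the spherical Hessian satisfies $(d-2)I+\operatorname{Hess}V\succeq\rho I$ with $\rho>0$. Then, by Bakry–Émery and Otto–Villani [20, 21]:

- $\operatorname{Var}_\nu f\le\rho^{-1}\nu\|\nabla f\|^2$;
- $\nu(f>\nu f+t)\le e^{-\rho t^2/2}$ for every 1-Lipschitz $f$;
- any $\mu$ can be coupled with $\nu$ at mean squared distance at most $2\,\mathrm{KL}(\mu\|\nu)/\rho$.

**(T4)** For a probability density $f$ with respect to $\sigma$ [20, §6.8],
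$$\int f\log f\,d\sigma\le\frac{d-1}2\log\Bigl(1+\frac{\int\|\nabla f\|^2/f\,d\sigma}{(d-1)(d-2)}\Bigr).$$

**(T5)** For a projection $P$ of rank $N$ and $\delta\in(0,1)$, we have $\int e^{(1-\delta)d\|Pv\|^2/2}d\sigma\le\delta^{-N/2}$. To see this, use Jensen's inequality to replace $d$ by an independent $\chi^2_d$ variable.

Finally, $\Psi$ is increasing, $\Psi(y)/y$ is decreasing, $1\le\Psi(y)\le1+y$, and $\int_0^Je^{-\omega x}dx=J/\Psi(\omega J)$.

## 3. The one-block inequality

Put $\beta=\theta/(1+\theta)$.

**Proposition 3.** Let $\epsilon'>0$, and let $\gamma>0$ satisfy
$$\gamma\theta^2<1,\qquad \beta\bigl(1+\sqrt\gamma+\sqrt{\gamma\theta}\bigr)^2<1.\tag{1}$$
There are $c_1,C_1>0$ such that the following holds for large $d$. Let $X$ be a block of $m\le\gamma d$ samples. Let $\Pi$ take at most $e^B$ values, and suppose that
$$\Pr(\Pi=\pi\mid v,X)=a_\pi(X)\,r_\pi(v),\qquad a_\pi\ge0,\quad\sum_\pi a_\pi\le1,\quad 0\le r_\pi\le e^{c_1d}.$$
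Define
$$K=\mathbb E\log r_\Pi(v),\qquad D=\mathbb E\log\frac{\mathbb P_va_\Pi}{\mathbb P_0a_\Pi}.$$
Then
$$D\le\Bigl(\frac{\gamma\theta^2}{1-\gamma\theta^2}+\epsilon'\Bigr)K+C_1\Bigl(1+\frac Bd\Bigr).$$

Think of $\Pi$ as a transcript. Then $D$ is the information about $v$ contributed by this block, and $K$ is the information contributed by everything else. Up to $O(1+B/d)$, a block can only amplify what is already known.

The proof splits the posterior second moment of $v$ into a few heavy eigendirections and a light remainder. Steps 2 and 3 bound $D$ by the heavy mass. Step 4 bounds the heavy mass by information.

### Step 0. Smoothing

Fix a small $s>0$. Write $X=\sqrt{1-s}\,\tilde X+\sqrt s\,\Xi$, where $\tilde X$ is a block with spike strength $\theta/(1-s)$ and $\Xi$ is an independent standard Gaussian matrix.

The hypotheses hold for $\tilde X$ with $\tilde a_\pi(\tilde X)=\mathbb E_\Xi a_\pi(X)$, and $K$ and $D$ are unchanged. After discarding values of probability zero, each $\tilde a_\pi$ is smooth and positive, with bounded gradient. Moreover,
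$$\nabla\log\tilde a_\Pi(\tilde X)=\sqrt{(1-s)/s}\;\mathbb E[\Xi\mid\tilde X,v,\Pi].$$
By (T1) with linear test functions, the mean squared norm of this gradient is at most $(2/s)\,I(\Xi;\Pi\mid\tilde X,v)\le2B/s$.

The conditions (1) are open, and the claimed coefficient is continuous in $\theta$. So we may choose $s$ small, replace $B$ by $2B/s$, and drop the tildes. Thus we assume that $\Gamma=\nabla\log a_\Pi(X)$ satisfies
$$\mathbb E\|\Gamma\|_F^2\le B,\qquad\mathbb E[\Gamma\mid X,v]=0.\tag{2}$$
The second identity follows by differentiating $\sum_\pi a_\pi(X)r_\pi(v)=1$.

### Step 1. Geometry of the posterior

For $\|w\|\le1$ define
$$\ell(X,w)=\tfrac\beta2\|Xw\|^2+\tfrac m2\log(1-\beta\|w\|^2).$$
Then $\mathbb P_0e^{\ell(\cdot,w)}=1$, and $e^{\ell(\cdot,v)}=d\mathbb P_v/d\mathbb P_0$ for unit $v$.

Let $\nu=\mathrm{Law}(v|X)$ and $\mu=\mathrm{Law}(v|X,\Pi)$, and put
$$\bar Q=\nu(vv^\top),\quad Q=\mu(vv^\top),\quad k=\mathrm{KL}(\mu\|\nu),\quad A=X^\top X,\quad\phi(X)=\log\int e^{\ell(X,v)}d\sigma.$$
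By (T1), $\mathbb Ek=I(v;\Pi|X)\le K$.

Fix a small $\delta>0$ and put $\eta=\delta^3$. Constants $C$ do not depend on $\delta$. We write $\mathcal E$ for any quantity bounded in absolute value by
$$C\delta K+C_\delta(1+B/d).$$

Several estimates below hold outside events of probability $e^{-c_\delta d}$. The quantities being averaged are bounded by polynomials in $d$ and the norms of the blocks, multiplied in one case by $\|\Gamma\|_F$. By Cauchy–Schwarz these events contribute $\mathcal E$, and we omit them.

**The posterior given $X$.** By (1), there is $c_0>0$ such that the convex set
$$\mathcal G=\{X:\beta\|X\|^2\le(1-2c_0)d\}$$
has probability at least $1-e^{-cd}$ under both $\mathbb P_v$ and $\mathbb P_0$.

The spherical Hessian of $-\frac\beta2v^\top Av$ is at least $-\beta\|A\|$. So for $X\in\mathcal G$, (T3) applies to $\nu$ with $\rho=c_0d$. Since $\nu$ is symmetric, it follows that $\bar Q\preceq I/(c_0d)$.

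We have $\nabla\phi=\beta X\bar Q$. On $\mathcal G$, (T3) gives
$$\nabla^2\phi[H,H]=\beta\,\nu\|Hv\|^2+\beta^2\operatorname{Var}_\nu\langle Xv,Hv\rangle\le\frac Cd\|H\|_F^2.\tag{3}$$
Expand $\phi(Z+\sqrt\theta gv^\top)$ around $Z$. The linear term has mean zero, so (3) yields
$$\mathbb E\phi(X)-\mathbb P_0\phi\le C.\tag{4}$$
Since $\mathbb P_0\phi\le0$ by Jensen's inequality, also $\mathbb E\phi(X)\le C$.

**Heavy and light parts.** Put $\tau_0=1/(\eta d)$. For $\tau\ge\tau_0$, let $P_\tau$ project onto the eigenvectors of $Q$ with eigenvalue greater than $\tau$. Set
$$N_\tau=\operatorname{rank}P_\tau,\qquad H_\tau=\operatorname{tr}(QP_\tau),\qquad L_\tau=Q(I-P_\tau).$$
We claim that on $\mathcal G$,
$$H_\tau\le Ck/d,\qquad N_\tau\le C\eta k,\qquad\|L_\tau-\bar Q\|_F^2\le C\tau k/d.\tag{5}$$

By (T3), couple $v\sim\mu$ and $u\sim\nu$ with $\mathbb E\|v-u\|^2\le2k/(c_0d)$. Since $N_\tau\le H_\tau/\tau\le\eta dH_\tau$,
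$$\sqrt{H_\tau}\le\sqrt{N_\tau/(c_0d)}+\sqrt{2k/(c_0d)}\le\tfrac12\sqrt{H_\tau}+\sqrt{2k/(c_0d)}.$$
This gives the first two bounds.

For the third, write $Q-\bar Q=\mathbb E[(v-u)v^\top+u(v-u)^\top]$ and multiply on both sides by $I-P_\tau$. The inequality $\|\mathbb E\,ab^\top\|_F^2\le\mathbb E\|a\|^2\,\|\mathbb E\,bb^\top\|$ bounds the Frobenius norm of the result by $C\sqrt{\tau k/d}$. The same multiplication changes $\bar Q$ by at most $2\sqrt{N_\tau}/(c_0d)\le C\sqrt{\tau k/d}$. This proves (5).

**The heavy projection is small.** Put $h_0=\|P_{\tau_0}v\|^2$. Since $N_{\tau_0}\le\eta d$, on $\mathcal G$ we have $\nu\|P_{\tau_0}v\|\le\sqrt{\eta/c_0}\le\sqrt\delta/2$. By (T3), $\nu(h_0>\delta)\le e^{-c_0\delta d/8}$ for each value of $\Pi$.

Choose $c_1=c_0\delta/16$. Using $r_\pi\le e^{c_1d}$ and $\sum_\pi a_\pi\le1$, we obtain
$$\Pr(h_0>\delta,\ X\in\mathcal G)\le e^{-c_1d}.\tag{6}$$

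**Averaging the threshold.** Put $\tau_1=e^{2/\eta}\tau_0$. Choose a smooth distribution function $F$ of a law on $[\tau_0,\tau_1]$ with $xF'(x)\le\eta$. Write $\operatorname{Av}$ for averaging over $\tau$ with this law, and define
$$f(x)=xF(x),\qquad G=f(Q)=\operatorname{Av}QP_\tau,\qquad\bar h=\mathbb E\operatorname{tr}G=\operatorname{Av}\mathbb EH_\tau.$$
If $q_a$ are the eigenvalues of $Q$, then
$$\operatorname{Av}\tau N_\tau=\sum_a\int_0^{q_a}xF'(x)\,dx\le\eta H_{\tau_0}.\tag{7}$$

### Step 2. Transport to a null block

Fix $\tau\in[\tau_0,\tau_1]$. By a volume argument, the projections of rank $N$ have a $\delta$-net in operator norm of size at most $(5/\delta)^{Nd}$. Round $P_\tau$ to a net point $\hat P$ of the same rank, and let $S=(\Pi,\hat P)$. The entropy of $S$ is at most $B+\log(d+1)+d\log(5/\delta)\,\mathbb EN_\tau$.

The matrix $\hat P-P_\tau$ has rank at most $2N_\tau$. The $2N_\tau$ largest eigenvalues of $Q$ sum to at most $2H_\tau$. Hence
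$$\|(\hat P-P_\tau)Q\|_*\le2\delta H_\tau.\tag{8}$$

Define
$$\Delta_\tau=\mathbb E\ell(X,v)-I(v;X|S),\qquad\Delta=\operatorname{Av}\Delta_\tau.$$
Given $v$ and $\Pi=\pi$, the block has density $e^{\ell(X,v)}a_\pi(X)/\mathbb P_va_\pi$ with respect to $\mathbb P_0$. Applying (T1) with reference density $a_\pi/\mathbb P_0a_\pi$ gives $I(v;X|\Pi)\le\mathbb E\ell(X,v)-D$. Also $I(v;X|S)\le I(v;X|\Pi)$, because $\hat P$ is a function of $(X,\Pi)$. Therefore
$$D\le\Delta.\tag{9}$$

For each value of $S$, use (T2) to couple $\mathrm{Law}(X|S)$ with $\mathbb P_0$. This produces $X'\sim\mathbb P_0$ that is independent of $S$, and conditionally independent of $v$ given $(X,S)$. It satisfies
$$\mathbb E\|X-X'\|_F^2\le2I(X;S)+2\mathbb E\phi(X)\le2B+2d+2d\log(5/\delta)\,\mathbb EN_\tau.\tag{10}$$

Let $w=(I-\hat P)v$, which is a function of $(v,S)$. By data processing and (T1),
$$I(v;X|S)\ge I(v;X'|S)=I(v,S;X')\ge\mathbb E\ell(X',w).$$
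Since $(1-\beta\|w\|^2)/(1-\beta)=1+\theta\|\hat Pv\|^2$, this gives
$$\Delta_\tau\le\tfrac\beta2\,\mathbb E\bigl[\|Xv\|^2-\|X'w\|^2\bigr]-\tfrac m2\,\mathbb E\log\bigl(1+\theta\|\hat Pv\|^2\bigr).\tag{11}$$

If $h_0\le\delta$, then $\|\hat Pv\|^2\le4\delta$. So by (5), (6) and (8), the last term of (11) equals $-\frac{m\theta}2\mathbb EH_\tau+\mathcal E$.

Given $(X,\Pi,X')$, the law of $v$ is $\mu$. So by (5) and (8), the first term of (11) equals
$$\tfrac\beta2\,\mathbb E\langle A,QP_\tau\rangle+\tfrac\beta2\,\mathbb E\langle X^\top X-X'^\top X',L_\tau\rangle+\mathcal E.$$
For $X,X'\in\mathcal G$, we use $L_\tau\succeq0$, followed by (3) and (5):
$$\begin{aligned}\tfrac\beta2\langle X^\top X-X'^\top X',L_\tau\rangle&\le\beta\langle XL_\tau,X-X'\rangle\\&=\langle\nabla\phi(X),X-X'\rangle+\beta\langle X(L_\tau-\bar Q),X-X'\rangle\\&\le\phi(X)-\phi(X')+\tfrac Cd\|X-X'\|_F^2+C\sqrt{\tau k}\,\|X-X'\|_F\\&\le\phi(X)-\phi(X')+\delta k+\tfrac{C\tau}\delta\|X-X'\|_F^2.\end{aligned}$$
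Take expectations and average over $\tau$. By (4), (5), (7) and (10), the result is at most
$$C+\delta K+\frac{C\tau_1}\delta(B+d)+\frac{C\eta\log(5/\delta)}\delta K+\mathcal E.$$
This is $\mathcal E$, because $\eta=\delta^3$ and $\tau_1=C_\delta/d$. We have proved
$$\Delta\le\tfrac\beta2\,\mathbb E\langle A,G\rangle-\tfrac{m\theta}2\,\bar h+\mathcal E.\tag{12}$$

### Step 3. Integration by parts

We now show that
$$\mathbb E\langle A,G\rangle\le(1+\theta)^2m\bar h+\mathcal E.\tag{13}$$

The joint density of $(X,\Pi)$ is proportional to $e^{-\|X\|_F^2/2}a_\pi(X)\int r_\pi e^{\ell}d\sigma$. It has Gaussian decay, and its logarithmic gradient is $-X+\Gamma+\beta XQ$. The vector field $XG$ is smooth, with polynomially bounded first derivatives. Integration by parts gives
$$\mathbb E\langle A,G\rangle=\mathbb E\operatorname{div}(XG)+\beta\,\mathbb E\operatorname{tr}(AGQ)+\mathbb E\langle\Gamma,XG\rangle.\tag{14}$$

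**The term containing $\Gamma$.** By (2), $\mathbb E\langle\Gamma,X\bar Q\rangle=0$ and $\mathbb E\langle\Gamma,XQ\rangle=\mathbb E\langle\Gamma,Xvv^\top\rangle=0$. Since $G=Q-\operatorname{Av}L_\tau$, the bounds (2) and (5) give
$$|\mathbb E\langle\Gamma,XG\rangle|=|\operatorname{Av}\mathbb E\langle\Gamma,X(L_\tau-\bar Q)\rangle|\le C\sqrt{B\tau_1K}+\mathcal E=\mathcal E.$$
This cancellation is what lets the transcript depend on $X$ through many rounds.

**The divergence.** Let $\mathcal D$ be the derivative of the matrix function $f$ at $Q$. In an eigenbasis of $Q$,
$$\mathcal D[H]_{ab}=f^{[1]}(q_a,q_b)H_{ab},\qquad f^{[1]}(x,y)=\frac{f(x)-f(y)}{x-y},$$
with $f^{[1]}(x,x)=f'(x)$. Since $\partial Q/\partial X_{ij}=\beta\,\mu[(Xv)_iv_j(vv^\top-Q)]$,
$$\operatorname{div}(XG)=m\operatorname{tr}G+\beta\,\mu\langle Av,\mathcal D[vv^\top]v\rangle-\beta\operatorname{tr}\bigl(Af'(Q)Q^2\bigr).$$
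We have $f'\ge F$ and $A\succeq0$, so $\operatorname{tr}(Af'(Q)Q^2)\ge\operatorname{tr}(AGQ)$. Hence (14) gives
$$\mathbb E\langle A,G\rangle\le m\bar h+\beta\,\mathbb E\langle Av,\mathcal D[vv^\top]v\rangle+\mathcal E.\tag{15}$$

For $x>y$ we have $f^{[1]}(x,y)=F(x)+y\,\frac{F(x)-F(y)}{x-y}$. Consequently, for all $x,y\ge0$,
$$f^{[1]}(x,y)=F(x)+F(y)-F(x\wedge y)+e(x,y),$$
where $0\le e\le\eta$, and $e=0$ if $x,y\le\tau_0$.

Put $h=v^\top F(Q)v$. In the eigenbasis, the last display gives
$$(\mathcal D[vv^\top]v)_a=\bigl(F(q_a)+h+\omega_a\bigr)v_a,\qquad|\omega_a|\le\begin{cases}\eta h_0,&q_a\le\tau_0,\\\eta+h_0,&q_a>\tau_0.\end{cases}$$
We bound the three resulting contributions to $\mathbb E\langle Av,\mathcal D[vv^\top]v\rangle$.

1. The first is $\mathbb E\langle Av,F(Q)v\rangle=\mathbb E\langle A,G\rangle$.

2. The second is $\mathbb E[h\|Xv\|^2]$. Here $\mathbb Eh=\bar h$, and $\|Xv\|^2\le(1+\theta)m+\delta d$ outside an exponentially unlikely event. So this term is at most $(1+\theta)m\bar h+\mathcal E$.

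3. When $h_0\le\delta$, the third is at most
$$\eta h_0\|A\|+2\delta\,\|P_{\tau_0}v\|\,\|P_{\tau_0}Av\|.$$
The matrix $AP_{\tau_0}A$ has rank at most $N_{\tau_0}$ and norm at most $\|A\|^2$, so $\mu\|P_{\tau_0}Av\|^2\le\|A\|^2H_{\tau_0}$. The $\mu$-average of the display is therefore at most $3\delta\|A\|H_{\tau_0}\le C\delta k$. By (6), this term contributes $\mathcal E$.

Substituting into (15) and using $\beta(1+\theta)=\theta$, we get
$$(1-\beta)\,\mathbb E\langle A,G\rangle\le(1+\theta)m\bar h+\mathcal E,$$
which is (13). Together with (12), it gives
$$\Delta\le\tfrac12m\theta^2\,\bar h+\mathcal E.\tag{16}$$

### Step 4. Heavy mass costs information

By (T1), $I(v;X)\le\mathbb E\ell(X,v)$. The chain rule then gives
$$I(v;S)=I(v;X)+I(v;\Pi|X)-I(v;X|S)\le K+\Delta_\tau.$$
By (T1) and (T5),
$$\tfrac{(1-\delta)d}2\,\mathbb E\|\hat Pv\|^2\le I(v;S)+\tfrac12\log(1/\delta)\,\mathbb EN_\tau.$$
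Averaging over $\tau$ and using (5) and (8), we obtain $\frac d2\bar h\le K+\Delta+\mathcal E$. Now (16) gives
$$\Delta\le\gamma\theta^2(K+\Delta)+\mathcal E.$$
Rearrange, apply (9), and choose $\delta$ small in terms of $\epsilon'$. This proves Proposition 3. ∎

## 4. Proof of Theorem 1(a)

We may fix the random seed. We may also assume that $d$ is large and $p\le d^2/M$, since otherwise the bound is trivial.

Choose $\gamma$ satisfying (1) and $\gamma\theta^2\le\epsilon/16$. Choose $\epsilon'$ so that the coefficient in Proposition 3 equals $q=(1+\epsilon/4)\gamma\theta^2$.

Split the samples into $J=\lceil n/\lfloor\gamma d\rfloor\rceil$ consecutive blocks $X^1,\dots,X^J$, each of size at most $\gamma d$. With $y=p^{-1}\log(d^2/M)$, the hypothesis on $n$ gives
$$qJ\le(1-\epsilon/2)\Psi(y).\tag{17}$$

There are $T=pJ$ rounds, and round $t$ reads block $j(t)\equiv t\pmod J$. Let $\Pi_t$ list the memory states at the ends of rounds $1,\dots,t$. For a list $\pi$ of length $t$,
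$$\mathbf 1\{\Pi_t=\pi\}=\prod_ja^j_\pi(X^j),$$
where $a_\pi^j$ indicates that block $j$ produces all the transitions of $\pi$ assigned to it. Discard lists of probability zero, and define
$$\Lambda_j(\pi,v)=\log\frac{\mathbb P_va^j_\pi}{\mathbb P_0a^j_\pi},\qquad\Lambda_j(t)=\Lambda_j(\Pi_t,v).$$
The process $\Lambda_j(t)$ starts at zero and changes only when block $j$ is read. Given $v$, the process $e^{-\Lambda_j(t)}$ is a likelihood-ratio martingale of mean one.

Let $t_*$ be the first round in which some $\Lambda_j$ exceeds $c_1d/(2J)$, with $t_*=\infty$ if there is none. Put
$$D_j(t)=\mathbb E\Lambda_j(t\wedge t_*),\qquad z_t=D_{j(t)}(t),$$
and set $z_t=0$ for $t\le0$.

**A recursion.** Fix $t$ and write $j=j(t)$. If $t_*\le t$ and $j(t_*)\ne j$, let $u=t_*-1$. Otherwise let $u=t\wedge t_*$. Thus $\Pi_u$ omits the message that crosses the threshold whenever that message comes from another block.

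On the event $\Pi_{|\pi|}=\pi$, whether $u=|\pi|$ is determined by $v$, $\pi$ and the blocks other than $X^j$. Hence
$$\Pr(\Pi_u=\pi\mid v,X^j)=a^j_\pi(X^j)\,w_\pi(v)\prod_{i\ne j}\mathbb P_va^i_\pi$$
for some $w_\pi\in[0,1]$. Moreover, $w_\pi(v)=0$ unless $\Lambda_i(\pi,v)\le c_1d/(2J)$ for every $i\ne j$.

Proposition 3 therefore applies to $X^j$ and $\Pi_u$, with $B=TM+1$ and
$$a_\pi=\frac{a^j_\pi\prod_{i\ne j}\mathbb P_0a^i_\pi}{T+1},\qquad r_\pi=(T+1)\,w_\pi\exp\sum_{i\ne j}\Lambda_i(\pi,\cdot).$$
Indeed, the lists of each length contribute at most $1/(T+1)$ to $\sum_\pi a_\pi$. Also $r_\pi\le(T+1)e^{c_1d/2}\le e^{c_1d}$, because $T=O(d\log d)$.

By construction, $\Lambda_j(u)=\Lambda_j(t\wedge t_*)$, and $\Lambda_i(u)\le\Lambda_i(t\wedge t_*)$ for $i\neq j$. So $D=z_t$ and $K\le\log(T+1)+\sum_{i=1}^{J-1}z_{t-i}$. The proposition gives
$$z_t\le q\sum_{i=1}^{J-1}z_{t-i}+b,\qquad b=CTM/d.\tag{18}$$

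**Solving the recursion.** Put $\omega=(1-\epsilon/4)y/J$. By (17),
$$q\sum_{i=1}^{J-1}e^{-\omega i}\le\frac{qJ}{\Psi(\omega J)}\le\frac{1-\epsilon/2}{1-\epsilon/4}\le1-\frac\epsilon4.$$
By induction, for $t\le T$,
$$z_t\le\frac{4b}\epsilon e^{\omega t}\le CTd\,(M/d^2)^{\epsilon/4}.$$

**Conclusion.** By the martingale property, the negative part of $\Lambda_j(T\wedge t_*)$ has mean at most one. Markov's inequality gives
$$\Pr(t_*\le T)\le\frac{2J}{c_1d}\sum_j\bigl(D_j(T)+1\bigr).$$
Applying (T1) with the reference weights $(T+1)^{-1}\prod_j\mathbb P_0a_\pi^j$ gives
$$I(v;\Pi_{T\wedge t_*})\le\sum_jD_j(T)+\log(T+1).$$
Since $J\le C(1+\log(d^2/M))$, we conclude that
$$\Pr(t_*\le T)+\frac1d\,I(v;\Pi_{T\wedge t_*})\le Cp\,(M/d^2)^{\epsilon/5}.\tag{19}$$

There is a unit vector $\tilde v$, determined by $\Pi_{T\wedge t_*}$, that equals $\hat v$ whenever $t_*>T$. By (T1) and (T5) with $\delta=1/2$,
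$$\mathbb E\langle\tilde v,v\rangle^2\le\frac4d\bigl(I(v;\Pi_{T\wedge t_*})+1\bigr).$$
Together with (19), this proves (a). ∎

## 5. Proof of Theorem 1(b)

We construct a block Krylov method whose growth rate matches (18). Round-robin block updates were studied in [22]. Our analysis uses the Gaussian conditioning technique of [23].

### Parameters

Let $y=p^{-1}\log(d^2/M)$ and $\gamma=\epsilon/(16\theta^2)$. Put
$$m=\lfloor\gamma d\rfloor,\qquad\lambda=\frac{\theta^2m}d,\qquad J=\Bigl\lfloor\frac{(1+\epsilon)n^*}m\Bigr\rfloor,\qquad k=\Bigl\lfloor\frac M{d\log^4d}\Bigr\rfloor.$$
Then $\log d\ll k\le d^{1-\epsilon}$ and $\log(d/k)=(1+o(1))py$. We use $J$ blocks $X^j=Z^j+\sqrt\theta g_jv^\top$ of size $m$, and ignore any remaining samples.

Let $y_1=(1+\epsilon/4)\max(y,\epsilon/4)$ and $\omega_0=y_1/J$. Since $\Psi(y_1)\le(1+\epsilon/4)^2\Psi(y)$,
$$\lambda\sum_{i=1}^{J-1}e^{-\omega_0i}\ge\frac{\lambda J}{\Psi(y_1)}-\lambda\ge\frac{1+\epsilon}{(1+\epsilon/4)^2}-2\lambda\ge1+\frac\epsilon8.$$
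Also $\omega_0\ge\lambda(1-e^{-y_1})/2\ge c$. So the left side is still at least one after truncating the sum at some $w\le\min(J-1,C)$.

Choose $\omega\in[\omega_0,\lambda]$ so that the weights $b_i=\lambda e^{-\omega i}$, for $1\le i\le w$, sum to one. Put $\rho_t=e^{\omega t/2}\sqrt{k/d}$.

Let $T$ be the largest integer with $\rho_T\le\rho_*$, where $\rho_*$ is a small constant chosen below. Then $T\le\log(d/k)/\omega_0$. Hence $T\le pJ$ and $T=O(\log d)$.

### The algorithm

Write $\operatorname{pol}(V)=V(V^\top V)^{-1/2}$. Let the $d\times k$ matrices $Y_{1-w},\dots,Y_0$ together form a uniformly random orthonormal frame.

In round $t=1,\dots,T$, with $j\equiv t\pmod J$, compute
$$U_t=\sum_{i=1}^w\sqrt{b_i}\,Y_{t-i},\qquad P_t=\operatorname{pol}(\mathsf L_tX^jU_t),\qquad Y_t=\operatorname{pol}\bigl(\mathsf R_t(X^j)^\top P_t\bigr).$$
Here $\mathsf L_t$ projects away from the earlier $P_s$ belonging to the same block, and $\mathsf R_t$ projects away from all earlier $Y_s$. The output is the top left singular vector of the last matrix $\mathsf R_T(X^j)^\top P_T$.

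### Analysis

The $Y_s$ are mutually orthogonal. So $U_t$ has orthonormal columns, and since $w<J$, it is orthogonal to the earlier $U_s$ of the same block.

Condition on $v$, the $g_j$, and the initial frame. Reveal the products $Z^jU_t$ and $(Z^j)^\top P_t$ in order. At every stage, the part of $Z^j$ orthogonal to its previous left and right queries is a fresh Gaussian matrix.

Therefore, conditionally on the past and after scaling, each argument of $\operatorname{pol}$ has the form
$$V=\mathsf R\,(xf^\top+N^{-1/2}\Xi).$$
Here $\Xi$ is a standard $N\times k$ Gaussian matrix, $x$ is a unit vector, and $\mathsf R$ is a projection of corank $O(k\log d)$. With $a_t=Y_t^\top v$ and $a'_t=P_t^\top g_j/\|g_j\|$, the two cases are:

| Matrix | $N$ | $\mathsf R$ | $x$ | $f$ |
|---|---|---|---|---|
| $P_t$ | $m$ | $\mathsf L_t$ | $g_j/\lVert g_j\rVert$ | $\sqrt{\theta/m}\,\lVert g_j\rVert\,U_t^\top v$ |
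| $Y_t$ | $d$ | $\mathsf R_t$ | $v$ | $\sqrt{\theta/d}\,\lVert g_j\rVert\,a_t'$ |

Put $\varepsilon_d=d^{-\epsilon/3}$. Each of the $O(\log d)$ estimates below fails with probability $O(d^{-5})$.

First, $\|g_j\|^2=(1+O(\varepsilon_d))m$. Next, the initial vectors $a_s$ are disjoint blocks of coordinates of a uniform unit vector. Since $k\gg\log d$,
$$\langle a_s,a_{s'}\rangle=\frac kd\bigl(\mathbf 1_{s=s'}+o(1)\bigr)\qquad(s,s'\le0).$$
Let $e$ be their normalized sum. Then, for $s\le0$,
$$\|a_s\|\le C\rho_s,\qquad\langle a_s,e\rangle\ge\frac{\rho_s}{2\sqrt w}.\tag{20}$$

Whenever $\|f\|\le1/2$, Gaussian concentration gives
$$\bigl\|V^\top V-I-\|\mathsf Rx\|^2ff^\top\bigr\|\le\varepsilon_d,\qquad V^\top x=\|\mathsf Rx\|^2f+\xi,\tag{21}$$
where $\|\xi\|\le C\sqrt{k/d}$ and $|\langle\xi,e\rangle|\le C\sqrt{(\log d)/d}$. Consequently,
$$\operatorname{pol}(V)^\top x=f+\xi+O\Bigl(\bigl(\varepsilon_d+\|f\|^2+\|x-\mathsf Rx\|^2\bigr)\bigl(\|f\|+\|\xi\|\bigr)\Bigr).\tag{22}$$

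Suppose inductively that $\|a_s\|\le A_1\rho_s$ and $\|a'_s\|\le A_2\rho_s$ for $s<t$. Since $\rho_s$ grows geometrically, $\|x-\mathsf Rx\|^2=O(\rho_t^2)$ in both cases. Applying (22) twice gives
$$\frac{\|a_t'\|}{\rho_t}\le C(A_1+1)+O(\varepsilon_d+\rho_t^2)$$
and
$$\frac{a_t}{\rho_t}=\sum_{i=1}^wb_i\,\frac{a_{t-i}}{\rho_{t-i}}+\zeta_t+O(\varepsilon_d+\rho_t^2).\tag{23}$$
Here we used $\sqrt{\lambda b_i}\,e^{-\omega i/2}=b_i$. The noise satisfies
$$\|\zeta_t\|\le Ce^{-\omega t/2},\qquad|\langle\zeta_t,e\rangle|\le Ce^{-\omega t/2}\sqrt{(\log d)/k}.$$
The constants $C$ do not depend on $A_1$ or $A_2$. Those inside $O(\cdot)$ may.

The first term of (23) is a convex combination, so errors accumulate at most additively. Moreover,
$$\sum_t\|\zeta_t\|\le C,\qquad\sum_t|\langle\zeta_t,e\rangle|=o(1),\qquad\sum_{t\le T}(\varepsilon_d+\rho_t^2)\le o(1)+C\rho_*^2.$$
Choose $A_1$ large, then $A_2$ large, and then $\rho_*$ small. This closes the induction. Together with (20), it also gives $\langle a_T,e\rangle\ge\rho_T/(4\sqrt w)\ge c$.

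For the last matrix $V$, (21) now implies $\|\mathsf Rv\|^2\|f\|\ge c/2$. The top eigenvector of $V^\top V$ is therefore $\pm f/\|f\|+o(1)$. Using (21) once more, the output satisfies $|\langle\hat v,v\rangle|\ge c/4$.

### Memory

Store all the $Y_s$ and $P_s$, and the products $(X^{j})^\top P_s$ for the corresponding blocks. While reading block $j$, accumulate $X^jU_t$ and $(X^j)^\top X^jU_t$.

The columns of $P_t$ are known linear combinations of the columns of $X^jU_t$ and of the earlier $P_s$ of this block. So $(X^j)^\top P_t$ can be computed without rereading the block. The total storage is $O(dk\log d)$ numbers.

On the event above, all inverted matrices have bounded condition number, and we may also assume $\|X^j\|\le C\sqrt d$. Each round is then $d^{O(1)}$-Lipschitz in a $d^{-O(1)}$ neighbourhood of the exact trajectory. Since $T=O(\log d)$, keeping $O(\log^2d)$ bits per number changes the output by $o(1)$. The algorithm uses $O(dk\log^3d)\le M$ bits. ∎

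## 6. Proof of Theorem 2

The case $\kappa<1$ follows from Theorem 1(a). Let $\kappa>1$, and fix a small $\epsilon>0$.

**Lower bound.** Fix the seed, and apply Section 4 to the first $\lfloor(1-\epsilon)n^*\rfloor$ samples. By (19), the stopped transcript $\Pi$ satisfies $I(v;\Pi)\le d^{1-c}$. It contains the memory state after these samples, except with probability at most $d^{-c}$.

Let $X$ consist of the remaining $n_1$ samples. Then $\hat v$ agrees, except with probability $d^{-c}$, with a function $\tilde v$ of $(\Pi,X)$. Since $\Pi$ and $X$ are independent given $v$,
$$I(v;\Pi,X)\le d^{1-c}+I(v;X).$$

The posterior of $v$ given $X$ has mean Fisher information
$$\beta^2\,\mathbb E\|(I-vv^\top)X^\top Xv\|^2=\frac{n_1(d-1)\theta^2}{1+\theta}.$$
So (T4) and Jensen's inequality give
$$I(v;X)\le\frac{d-1}2\log\Bigl(1+\frac{n_1\theta^2}{(1+\theta)(d-2)}\Bigr).$$

For a fixed unit vector $u$, the variable $\sin^2(u,v)$ has law $\mathrm{Beta}(\frac{d-1}2,\frac12)$ under $\sigma$. Hence $\int(\sin^2(u,v))^{-(d-2)/2}d\sigma\le C\sqrt d$. By Jensen's inequality and (T1),
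$$\frac{d-2}2\log\frac1{\mathbb E\sin^2(\tilde v,v)}\le I(v;\Pi,X)+\log(C\sqrt d).$$
Since $n_1\asymp d\log d$, these bounds imply
$$\mathbb E\sin^2(\hat v,v)\ge(1-o(1))\frac{(1+\theta)d}{\theta^2n_1}-d^{-c}.$$
Letting $\epsilon\to0$ proves the lower bound.

**Upper bound.** Given a unit vector $u$ and $N\asymp d\log d$ fresh samples, a *power step* computes
$$z=\frac1{\theta N}\sum_{l=1}^N\bigl(\langle x_l,u\rangle x_l-u\bigr)$$
and returns $z/\|z\|$. This needs $O(d\log d)$ bits at inverse-polynomial precision. With $\Sigma=I+\theta vv^\top$,
$$\mathbb Ez=\langle u,v\rangle v,\qquad\operatorname{Cov}z=\frac{(u^\top\Sigma u)\Sigma+\Sigma uu^\top\Sigma}{\theta^2N}.\tag{24}$$

By Bernstein's inequality, the component of $z-\mathbb Ez$ in $\operatorname{span}(u,v)$ is $O(\sqrt{(\log d)/N})$ with probability $1-d^{-3}$. Given the numbers $\langle x_l,u\rangle$, the orthogonal component is isotropic Gaussian with coordinate variance $\sum_l\langle x_l,u\rangle^2/(\theta N)^2$. So with probability at least $1-d^{-2}$,
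$$\|z-\langle u,v\rangle v\|^2\le(1+o(1))\frac{(1+\theta)d}{\theta^2N}.\tag{25}$$

The algorithm has three stages.

1. Run Theorem 1(b) on the first $\lceil(1+\epsilon)n^*\rceil$ samples. This gives constant correlation with $v$.
2. Take a power step with the next $\lceil\epsilon n^*\rceil$ samples. By (25), the result $u$ satisfies $\sin^2(u,v)=O(d/n)$.
3. Take a power step from $u$ with the remaining $n_2$ samples, and output the result.

By (25), the final error is at most $(1+o(1))(1+\theta)d/(\theta^2n_2)$, except with probability $O(d^{-2})$. The same bound therefore holds in expectation.

**Entrywise limit.** Condition on $u$ and $v$ before the last stage. Then $z_i$ is an average of independent, identically distributed variables with uniformly bounded fourth moments. We have $v_i=O_P(d^{-1/2})$ and $u_i=o_P(1)$. So (24) and Lyapunov's theorem give
$$\sqrt{n_2}\,\bigl(z_i-\langle u,v\rangle v_i\bigr)\Rightarrow N\bigl(0,(1+\theta)/\theta^2\bigr).$$

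Both $|\langle u,v\rangle|$ and $\|z\|$ equal $1+O_P(d/n)$. Replacing $\langle u,v\rangle$ by its sign and normalizing $z$ therefore changes the left side by
$$O_P\bigl(\sqrt n\cdot d^{-1/2}\cdot d/n\bigr)=o_P(1).$$
The signs of $\langle u,v\rangle$ and $\langle\hat v,v\rangle$ agree with probability tending to one.

Finally, let $\epsilon\to0$ sufficiently slowly with $d$, so that $n_2\sim n-n^*$. This gives both the risk and the limit law. ∎

## References

1. I. Mitliagkas, C. Caramanis, P. Jain. Memory limited, streaming PCA. NeurIPS 2013.
2. P. Jain, C. Jin, S. Kakade, P. Netrapalli, A. Sidford. Streaming PCA: matching matrix Bernstein and near-optimal finite sample guarantees for Oja's algorithm. COLT 2016.
3. Z. Allen-Zhu, Y. Li. First efficient convergence for streaming k-PCA. FOCS 2017.
4. T. Pham, A. Rinaldo, P. Sarkar. Streaming PCA: averaging from a geometric perspective. arXiv:2609.23332.
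5. S. Kumar, S. Pandey, P. Sarkar. Beyond sin-squared error: linear-time entrywise uncertainty quantification for streaming PCA. arXiv:2506.12655.
6. H. Xu, H. Li. Inference and uncertainty quantification for streaming r-PCA. arXiv:2608.18374.
7. J. Baik, G. Ben Arous, S. Péché, *Ann. Probab.* 33 (2005); D. Paul, *Statist. Sinica* 17 (2007).
8. G. Ben Arous, R. Gheissari, A. Jagannath. Online stochastic gradient descent on non-convex losses from high-dimensional inference. *JMLR* 22 (2021).
9. A. Dey. The phase transition in online PCA depends on n/d log(d), not n/d. arXiv:2607.23914.
10. M. Simchowitz, A. El Alaoui, B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. arXiv:1804.01221.
11. R. Dudeja, D. Hsu. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. arXiv:2204.07526.
12. S. Garg, J. Hastings, C. Pabbaraju, V. Sharan. A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770.
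13. E. Price, Z. Xun. Spectral guarantees for adversarial streaming PCA. arXiv:2408.10332.
14. V. Sharan, A. Sidford, G. Valiant. Memory-sample tradeoffs for linear regression with small error. STOC 2019.
15. OpenAI. Memory and precision in noiseless Gaussian regression. Preprint, 2026.
16. R. Eldan, *Geom. Funct. Anal.* 28 (2018); T. Austin, *Ann. Probab.* 47 (2019).
17. M. Braverman, A. Garg, T. Ma, H. Nguyen, D. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. STOC 2016.
18. L. Barnes, Y. Han, A. Özgür. Lower bounds for learning distributions under communication constraints via Fisher information. *JMLR* 21 (2020).
19. M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).
20. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.
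21. F. Otto, C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000).
22. R. Rossetti, B. Nazer, G. Reeves. Linear operator approximate message passing. arXiv:2405.08225.
23. E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325 (2014).
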